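\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{mathtools}
\usepackage{natbib}
\usepackage[letterpaper, margin=1in]{geometry}

\newcommand{\F}{{\mathbb{F}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}
\newcommand{\cP}{{\mathcal{P}}}
\newcommand{\cQ}{{\mathcal{Q}}}
\newcommand{\cR}{{\mathcal{R}}}
\DeclareMathOperator{\codim}{codim}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}
\title{An exponential upper bound on tri-colored product-free sets\\ in the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A tri-colored product-free set in a group $G$ is a list of triples $(a_i,b_i,c_i)\in G^3$ for which
$a_ib_jc_k=1$ exactly when $i=j=k$. We prove that, for large $n$, such a set in the symmetric group
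$S_n$ has at most $e^{-n/700}\,n!$ triples. The proof uses Young symmetrizers in place of polynomials
to find an ideal of $\F_2[S_n]$ whose cube is zero and which fills all but an exponentially small
fraction of the algebra. The bound is tight up to the constant in the exponent: we construct sets of
size at least $(4/27)^n\,n!$. As a consequence, the group-theoretic approach to matrix multiplication
cannot prove $\omega=2$, or even $\omega<3$, using large symmetric or alternating groups or direct
products of them.
\end{abstract}

\section{Introduction} \label{sec:intro}

The polynomial method of \citet*{croot} and of \citet{eg} showed that progression-free subsets of
$(\Z/4\Z)^n$ and of $\F_p^n$ have exponentially small density. The method applies equally to
tri-colored sum-free sets, and for these it is sharp up to a subexponential factor. This was proved
for $\F_2^n$ by \citet{kleinberg}, and for all prime powers by \citet*{kss} together with
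\citet{norin} and \citet{pebody}. A main reason for studying tri-colored sets is matrix
multiplication. \citet{bccgnsu} used them to show that abelian groups of bounded exponent cannot
yield $\omega=2$ in the framework of \citet{cu} and \citet{cksu}.

Much less is known for nonabelian groups. \citet{petrov} recast the method in terms of zero divisors
in a group algebra, \citet{bccgu} applied it to a large class of nilpotent groups, and \citet{sawin}
applied it to the powers of any fixed group. These arguments draw their savings from a large normal
$p$-subgroup or from a large number of direct factors. The symmetric group has neither. It has been a
candidate for fast matrix multiplication from the start, because \citet{cu} found three subgroups of
$S_n$ with the triple product property whose orders have product $(n!)^{3/2}e^{-O(n)}$. Replacing
$e^{-O(n)}$ by $e^{-c\sqrt n}$, for a suitable constant $c$, would give a nontrivial bound on $\omega$.
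\citet{bccgu} showed that three Young subgroups cannot achieve this, and left open the case of
arbitrary subsets. Later \citet{bcgpu} excluded the groups of Lie type, which left the alternating
groups as the one infinite family of nonabelian simple groups still in play.

In this paper we prove the analogue of the cap set theorem for $S_n$, along with a lower bound of the
same shape, and we use it to exclude arbitrary subsets of symmetric and alternating groups.

\begin{definition} \label{def:tc}
A \emph{tri-colored product-free set}, or multiplicative matching, in a group $G$ is a list
$\{(a_i,b_i,c_i)\}_{i=1}^M$ of elements of $G^3$ such that $a_ib_jc_k=1$ exactly when $i=j=k$. We write
$M(G)$ for the largest possible value of $M$.
\end{definition}

\begin{theorem} \label{thm:main}
For all sufficiently large $n$,
\[
  (4/27)^n\, n! \;\le\; M(S_n) \;\le\; e^{-n/700}\, n! .
\]
\end{theorem}

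Thus $M(S_n)=n!\,e^{-\Theta(n)}$. The same is true of $A_n$, because $M(S_n)/4\le M(A_n)\le M(S_n)$.
To see the first inequality, keep the triples with the most common of the four possible sign patterns,
and replace each $(a,b,c)$ by $(ag,\,g^{-1}bh,\,h^{-1}c)$ for suitable fixed $g,h\in S_n$.

For comparison, the mixing theorem of \citet{gowers} bounds $M(S_n)/n!$ only by $O(n^{-1/3})$. For
the special case of sets with no solution to $xz=y^2$, \citet{kl} obtained a density bound that is
quasi-polynomial in $n$. We know of no earlier exponential bound for either problem, and
Corollary~\ref{cor:roth} supplies one for the second. The two constants in Theorem~\ref{thm:main}
are far apart, and we do not determine the exact exponential rate.

The upper bound rests on a conflict between two facts. Over $\F_2$, the sums over three Young
subgroups have product zero unless there are three set partitions, of the same three shapes, in which
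blocks from different partitions share at most one point. On the other hand, the limit shape of a
random Young diagram is too elongated for three such partitions to exist. The consequences for matrix
multiplication are derived in Section~\ref{sec:mm}.

\section{Upper Bound} \label{sec:ub}

We compose permutations from right to left. For $f\in\F_2[G]$ and $g\in G$ we write $f(g)$ for the
coefficient of $g$ in $f$. Note that $(ff')(1)=(f'f)(1)$ for all $f,f'\in\F_2[G]$. The following
theorem plays the part that the Croot--Lev--Pach lemma plays for abelian groups.

\begin{theorem} \label{thm:ideal}
For all sufficiently large $n$, the algebra $\F_2[S_n]$ has a two-sided ideal $J$ with
\[
  J^3=0 \qquad\text{and}\qquad \codim J\le \tfrac13\, e^{-n/700}\, n! .
\]
\end{theorem}

In particular, the multiplication tensor of $\F_2[S_n]$ has slice rank at most $e^{-n/700}n!$.
The ideal is built from the following objects.

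\begin{definition} \label{def:packing}
A \emph{$(k,m)$-packing} is a family $\cP$ of at most $k$ disjoint subsets of $[n]=\{1,\dots,n\}$,
called blocks, whose union has at least $m$ elements. Let $H_\cP\le S_n$ be the group of permutations
that map each block to itself and fix all the other points, and put
\[
  x_\cP=\sum_{h\in H_\cP} h\;\in\F_2[S_n].
\]
Let $J_{k,m}$ be the span of the elements $x_\cP\, g$, where $\cP$ is a $(k,m)$-packing and $g\in S_n$.
\end{definition}

If $\cP$ is a $(k,m)$-packing then so is $g\cP$, and $g\,x_\cP=x_{g\cP}\,g$. Hence $J_{k,m}$ is a
two-sided ideal.

\begin{lemma} \label{lem:cube}
If $m>n/3+k^2$, then $J_{k,m}^3=0$.
\end{lemma}

\begin{proof}
Let $\cP,\cQ,\cR$ be $(k,m)$-packings. We first show that
\begin{equation} \label{eq:trace}
  (x_\cP\, x_\cQ\, x_\cR)(1)=0 .
\end{equation}
Suppose that blocks from different packings always share at most one point. Then any two of the three
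unions $\bigcup\cP$, $\bigcup\cQ$, $\bigcup\cR$ share at most $k^2$ points, so together they cover at
least $3m-3k^2>n$ points. This is impossible. Therefore two of the groups $H_\cP,H_\cQ,H_\cR$ contain
a common transposition $t$. The left side of \eqref{eq:trace} is unchanged by cyclic shifts of the
three factors, so we may assume that $t\in H_\cP\cap H_\cQ$. Grouping the terms into cosets of
$\{1,t\}$ gives $x_\cP=y(1+t)$ and $x_\cQ=(1+t)y'$ for some $y,y'\in\F_2[S_n]$. Since $(1+t)^2=0$ in
characteristic $2$, we get $x_\cP x_\cQ=0$, and \eqref{eq:trace} follows.

Next we show that the whole product $z=x_\cP\, x_\cQ\, x_\cR$ vanishes. Any permutation occurring in
$z$ has the form $h_1h_2h_3$ with $h_1\in H_\cP$, $h_2\in H_\cQ$ and $h_3\in H_\cR$. Its coefficient
equals the coefficient of the identity in
\[
  h_1^{-1}\, z\, h_3^{-1}h_2^{-1}
  = x_\cP\, x_\cQ\, x_\cR\, h_2^{-1}
  = x_\cP\, (x_\cQ\, h_2^{-1})\, (h_2\, x_\cR\, h_2^{-1})
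  = x_\cP\, x_\cQ\, x_{h_2\cR} .
\]
That coefficient is zero by \eqref{eq:trace}, applied to $\cP$, $\cQ$ and $h_2\cR$. So $z=0$ for any
three packings. Finally, $J_{k,m}^3$ is spanned by the products
\[
  (x_\cP\, g)(x_\cQ\, g')(x_\cR\, g'')=x_\cP\; x_{g\cQ}\; x_{gg'\cR}\; gg'g'' ,
\]
all of which are zero.
\end{proof}

For $w\in S_n$, let $D_k(w)$ be the largest number of entries of the sequence $w(1),\dots,w(n)$ that
can be covered by $k$ disjoint decreasing subsequences. The next lemma is a straightening argument of
the kind that \citet{latyshev} used for polynomial identities.

\begin{lemma} \label{lem:codim}
The codimension of $J_{k,m}$ is at most the number of $w\in S_n$ with $D_k(w)<m$.
\end{lemma}

\begin{proof}
Order $S_n$ lexicographically by the sequences $w(1),\dots,w(n)$. Suppose $D_k(w)\ge m$, and let $\cP$
be the $(k,m)$-packing whose blocks are the sets of values of the decreasing subsequences. We claim
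that $w$ is the largest permutation occurring in $x_\cP\, w$.

Let $h\in H_\cP$ with $h\ne1$, and let $i$ be the first position at which $h(w(i))\neq w(i)$. Then
$w(i)$ lies in a block $P$. The elements of $P$ that exceed $w(i)$ occur at earlier positions, so $h$
fixes them. Hence $h(w(i))<w(i)$, and $hw$ precedes $w$. This proves the claim. Elements of $J_{k,m}$
with distinct largest terms are linearly independent, so $\dim J_{k,m}$ is at least the number of $w$
with $D_k(w)\ge m$.
\end{proof}

To estimate $D_k$ we use two classical results about the Young diagram $\lambda(w)$ that the
Robinson--Schensted correspondence assigns to $w$; see also \citet{romik}. We draw diagrams in the
positive quadrant, with the $j$th column standing over the interval $[j-1,j]$.

\begin{theorem}[\citealp{greene}; \citealp{ls}; \citealp{vk}] \label{thm:shape}
\leavevmode
\begin{enumerate}
\item $D_k(w)$ is the number of boxes in the first $k$ columns of $\lambda(w)$.
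\item Let $\Omega$ be the region bounded by the coordinate axes and the curve
\[
  x(\theta)=\frac2\pi(\sin\theta-\theta\cos\theta),\qquad
  y(\theta)=x(\theta)+2\cos\theta \qquad (0\le\theta\le\pi).
\]
If $w\in S_n$ is uniformly random, then the area of the symmetric difference between
$n^{-1/2}\lambda(w)$ and $\Omega$ tends to $0$ in probability as $n\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ideal}]
Let $\theta_0=5\pi/12$ and
\[
  t=x(\theta_0)=\frac{\sqrt6+\sqrt2}{2\pi}-\frac{5(\sqrt6-\sqrt2)}{24}=0.3992\ldots<0.4 .
\]
Put $k=\floor*{t\sqrt n}$, $m=\floor*{n/3}+k^2+1$ and $J=J_{k,m}$. Then $J^3=0$ by
Lemma~\ref{lem:cube}.

Since $x'(\theta)=\frac2\pi\,\theta\sin\theta$, the part of $\Omega$ lying over $[0,t]$ has area
\[
  \int_0^{\theta_0} y(\theta)\,x'(\theta)\,d\theta
  =\frac{t^2}{2}+\frac{\sin2\theta_0-2\theta_0\cos2\theta_0}{2\pi}
  =\frac{t^2}{2}+\frac1{4\pi}+\frac{5\sqrt3}{24}
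  >\frac{t^2}{2}+0.4404 .
\]
By Theorem~\ref{thm:shape}, $D_k(w)/n$ converges in probability to this area. It lies in $[0,1]$, so
its expectation converges too. As $m/n\to\frac13+t^2$, we obtain
\[
  \lim_{n\to\infty}\frac{\E\, D_k(w)-m}{n}>0.4404-\frac{t^2}{2}-\frac13>0.4404-0.08-\frac13>0.027 .
\]

Now generate $w$ as the relative order of $n$ independent uniform variables in $[0,1]$. Changing one
variable changes $D_k$ by at most $1$, since the changed entry can be deleted from whichever
subsequence contains it. The bounded differences inequality \citep{mcdiarmid} therefore gives
$\Pr[D_k\le \E\, D_k-s]\le e^{-2s^2/n}$ for all $s>0$. Together with Lemma~\ref{lem:codim}, this shows
that for large $n$,
\[
  \frac{\codim J}{n!}\le\Pr[D_k(w)<m]\le e^{-2(0.027)^2n}=e^{-0.001458\,n}\le\tfrac13\,e^{-n/700}.
  \qedhere
\]
\end{proof}

To pass from the ideal to sets of permutations, we use a leading-term argument due in essence to
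\citet{petrov} and \citet{st}. We state it in a form that will also serve in Section~\ref{sec:mm}.

\begin{lemma} \label{lem:cover}
Let $G$ be a finite group, and let $X\subseteq\F_2[G]$ be a subspace of codimension $d$ with $X^3=0$.
Let $A,B,C\subseteq G$, and call $(a,b,c)\in A\times B\times C$ a solution if $abc=1$. Suppose that
$\alpha,\beta,\gamma$ are injective real functions on $A,B,C$ respectively, and that
$\alpha(a)+\beta(b)+\gamma(c)=0$ for every solution. Then there are sets $A_0\subseteq A$,
$B_0\subseteq B$ and $C_0\subseteq C$, each of size at most $d$, such that every solution has
$a\in A_0$, $b\in B_0$ or $c\in C_0$.
\end{lemma}

\begin{proof}
The elements of $X$ supported on $A$ form a space of dimension at least $|A|-d$. Call $a\in A$
\emph{leading} if it minimizes $\alpha$ on the support of some nonzero element of this space. By
Gaussian elimination there are at least $|A|-d$ leading elements. Let $A_0$ consist of the others, and
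define $B_0$ and $C_0$ in the same way.

Suppose that all three entries of a solution $(a,b,c)$ are leading, as witnessed by
$f_1,f_2,f_3\in X$. Any solution $(a',b',c')$ drawn from the three supports has $\alpha(a')\ge\alpha(a)$,
$\beta(b')\ge\beta(b)$ and $\gamma(c')\ge\gamma(c)$. For both solutions the three values sum to zero,
so equality holds throughout and $(a',b',c')=(a,b,c)$. Hence $(f_1f_2f_3)(1)=1$, contradicting $X^3=0$.
\end{proof}

Now let $\{(a_i,b_i,c_i)\}_{i=1}^M$ be a tri-colored product-free set in $S_n$. The $a_i$ are
distinct, as are the $b_i$ and the $c_i$. Apply Lemma~\ref{lem:cover} with $X=J$,
$\alpha(a_i)=\beta(b_i)=i$ and $\gamma(c_i)=-2i$. Each element of $A_0$, $B_0$ or $C_0$ lies in just
one of the $M$ solutions, so $M\le3\codim J\le e^{-n/700}n!$. This is the upper bound in
Theorem~\ref{thm:main}. It implies an exponential form of Roth's theorem for $S_n$.

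\begin{corollary} \label{cor:roth}
If $n$ is sufficiently large and $A\subseteq S_n$ contains no three distinct elements with $xz=y^2$,
then $|A|\le e^{-n/1500}\,n!$.
\end{corollary}

\begin{proof}
Let $A'\subseteq A$ contain one square root of each element of $\{x^2 : x\in A\}$. If $x,y,z\in A'$
satisfy $xz=y^2$, then two of them coincide, and this forces $x=y=z$. So $\{(x,x,x^{-2}) : x\in A'\}$
is a tri-colored product-free set, and $|A'|\le e^{-n/700}n!$.

Writing $x=yu$, the equation $x^2=y^2$ becomes $y^{-1}uy=u^{-1}$. For each $u$, the number of such $y$
is at most the order of the centralizer of $u$. So the equation has at most $n!\,p(n)$ solutions in
$S_n$, where $p(n)\le e^{3\sqrt n}$ is the number of partitions of $n$. The Cauchy--Schwarz inequality
now gives $|A|^2\le|A'|\cdot n!\,p(n)$, and the corollary follows.
\end{proof}

\section{Lower Bound} \label{sec:lb}

The construction follows the principle of \citet{behrend}: once a few quadratic quantities are held
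fixed, every unwanted solution would make a sum of squares vanish.

To each $w\in S_n$ attach the multiset $\{x+w(x) : x\in[n]\}$. It has $n$ elements, each taking one of
$2n-1$ values, so the number of multisets that can arise is at most
\[
  \binom{3n-2}{n}\le\binom{3n}{n}\le\Bigl(\frac{27}{4}\Bigr)^n .
\]
Hence there is a set $W\subseteq S_n$ with $|W|\ge(4/27)^n\,n!$ whose members all have the same
multiset. List this multiset as $z_1,\dots,z_n$. For each $w\in W$ choose $v_w\in S_n$ such that
\begin{equation} \label{eq:label}
  z_{v_w(x)}=x+w(x)\qquad\text{for all }x\in[n],
\end{equation}
and define
\[
  a_w=v_w^{-1},\qquad b_w=v_w\,w^{-1},\qquad c_w=w .
\]
We claim that $\{(a_w,b_w,c_w)\}_{w\in W}$ is a tri-colored product-free set. Clearly $a_wb_wc_w=1$.

For the converse, let $Q=\sum_x x^2$. Squaring \eqref{eq:label} and summing over $x$ gives
\[
  \sum_j z_j^2=2Q+2\sum_x x\,w(x).
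\]
So the quantity $I=\sum_x x\,w(x)$ is the same for every $w\in W$.

Suppose that $a_{w''}\,b_{w'}\,c_w=1$ with $w,w',w''\in W$, that is,
$v_{w''}=v_{w'}\,(w')^{-1}\,w$. For $x\in[n]$ write $y(x)=w(x)$ and $\zeta(x)=z_{v_{w''}(x)}$. Applying
\eqref{eq:label} to $w''$ and to $w'$ gives two expressions for $\zeta(x)$:
\begin{equation} \label{eq:two}
  \zeta(x)=x+w''(x)
  \qquad\text{and}\qquad
  \zeta(x)=(w')^{-1}(y(x))+y(x).
\end{equation}
The first expression shows that $\sum_x x\,\zeta(x)=Q+I$. Since $y(x)$ runs over $[n]$, the second
shows that $\sum_x y(x)\,\zeta(x)=I+Q$. We also have $\sum_x x\,y(x)=I$ and
$\sum_x\zeta(x)^2=2Q+2I$. Therefore
\[
  \sum_x\bigl(\zeta(x)-x-y(x)\bigr)^2=(2Q+2I)+2Q+2I-2(Q+I)-2(Q+I)=0 .
\]
So $\zeta(x)=x+w(x)$ for every $x$. Comparing with \eqref{eq:two}, we find $w''=w$ and $w'=w$. This
proves the claim, and completes the proof of Theorem~\ref{thm:main}.

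\section{Matrix Multiplication} \label{sec:mm}

We recall the framework of \citet{cu} and \citet{cksu}.

\begin{definition} \label{def:stpp}
Triples $(R_i,T_i,U_i)$ of nonempty subsets of a finite group $G$ have the \emph{simultaneous triple
product property} if the equation
\[
  (r^{-1}t)\,(t'^{-1}u)\,(u'^{-1}r')=1,
\]
with $r\in R_i$, $t\in T_i$, $t'\in T_j$, $u\in U_j$, $u'\in U_k$ and $r'\in R_k$, holds only when
$i=j=k$, $r=r'$, $t=t'$ and $u=u'$. For a single triple this is the \emph{triple product property}.
\end{definition}

\citet{cksu} proved that for any such family the inequality
\begin{equation} \label{eq:cksu}
  \sum_i\bigl(|R_i||T_i||U_i|\bigr)^{\tau/3}\le\sum_\chi\chi(1)^\tau
\end{equation}
holds at $\tau=\omega$, where $\chi$ runs over the complex irreducible characters of $G$. A family
gives information about $\omega$ only if \eqref{eq:cksu} fails for some $\tau\in[2,3]$.

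\begin{theorem} \label{thm:mm}
There is a constant $n_0$ for which the following statements hold.
\begin{enumerate}
\item If $n\ge n_0$ and $R,T,U\subseteq S_n$ have the triple product property, then
\[
  |R||T||U|\le e^{-n/1400}\,(n!)^{3/2}.
\]
\item Let $G$ be a direct product of one or more symmetric or alternating groups, each of degree at
least $n_0$. Then every family in $G$ with the simultaneous triple product property satisfies
\eqref{eq:cksu} strictly, for every $\tau\ge2$. No such family yields a nontrivial bound on $\omega$.
\end{enumerate}
\end{theorem}

The subgroups of \citet{cu} mentioned in the introduction show that the first part is sharp up to the
constant in the exponent.

\begin{proof}
Let $\Gamma$ be any finite group such that $\F_2[\Gamma]$ has a subspace $X$ of codimension $d$ with
$X^3=0$. Consider a family in $\Gamma$ with the simultaneous triple product property, and let
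\[
  A=\bigcup_i R_i^{-1}T_i,\qquad B=\bigcup_i T_i^{-1}U_i,\qquad C=\bigcup_i U_i^{-1}R_i .
\]
Each element of $A$ has just one representation $r^{-1}t$ with $r\in R_i$ and $t\in T_i$. Indeed, if it
also equals $r'^{-1}t'$ with $r'\in R_j$ and $t'\in T_j$, then $(r^{-1}t)(t'^{-1}u)(u^{-1}r')=1$ for any
$u\in U_j$, and Definition~\ref{def:stpp} applies. The same holds for $B$ and $C$. Consequently,
\begin{equation} \label{eq:pack}
  \sum_i|R_i||T_i|,\quad \sum_i|T_i||U_i|,\quad \sum_i|U_i||R_i|\;\le\;|\Gamma| .
\end{equation}

Choose real numbers $\rho(i,r)$, $\sigma(i,t)$ and $\upsilon(i,u)$, for $r\in R_i$, $t\in T_i$ and
$u\in U_i$, that are linearly independent over the rationals. Define
\[
  \alpha(r^{-1}t)=\sigma(i,t)-\rho(i,r),\quad
  \beta(t^{-1}u)=\upsilon(i,u)-\sigma(i,t),\quad
  \gamma(u^{-1}r)=\rho(i,r)-\upsilon(i,u).
\]
These functions are injective. The solutions of $abc=1$ in $A\times B\times C$ are exactly the triples
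$(r^{-1}t,\,t^{-1}u,\,u^{-1}r)$ with $(r,t,u)\in R_i\times T_i\times U_i$ for some $i$, and
$\alpha+\beta+\gamma$ vanishes on each of them. So Lemma~\ref{lem:cover} gives at most $3d$ elements
that meet every solution. Each element meets solutions of only one index $i$, and it meets at most
$\max(|R_i|,|T_i|,|U_i|)$ of the $|R_i||T_i||U_i|$ solutions of that index. Therefore
\begin{equation} \label{eq:min}
  \sum_i\mu_i\le3d,\qquad\text{where }\;
  \mu_i=\min\bigl(|R_i||T_i|,\,|T_i||U_i|,\,|U_i||R_i|\bigr).
\end{equation}

For the first part, take $\Gamma=S_n$ and $X=J$. The square of $|R||T||U|$ is the product of $|R||T|$,
$|T||U|$ and $|U||R|$. By \eqref{eq:pack} and \eqref{eq:min} it is at most
$3d\,(n!)^2\le e^{-n/700}(n!)^3$, as required.

For the second part, put $\nu_i=|R_i||T_i|+|T_i||U_i|+|U_i||R_i|$. Then
$(|R_i||T_i||U_i|)^2\le\mu_i\nu_i^2$, so \eqref{eq:pack}, \eqref{eq:min} and H\"older's inequality give
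\begin{equation} \label{eq:holder}
  \sum_i\bigl(|R_i||T_i||U_i|\bigr)^{2/3}\le(3d)^{1/3}\,(3|\Gamma|)^{2/3}.
\end{equation}
Let the factors of $G$ have degrees $n_1,\dots,n_\ell$, let $N=\sum_j n_j$, and regard $G$ as a
subgroup of $\Gamma=\prod_j S_{n_j}$. Let $J_j\subseteq\F_2[S_{n_j}]$ be the ideal from
Theorem~\ref{thm:ideal}, and extend a basis of $J_j$ to a basis of $\F_2[S_{n_j}]$. Tensor products of
these basis vectors form a basis of $\F_2[\Gamma]$. For each such product, let $K$ be the set of $j$
for which the $j$th factor lies outside $J_j$. Define $X$ to be the span of the products with
$\sum_{j\in K}n_j<N/3$.

Given any three of these products, some index $j$ lies in none of their sets $K$. Since $J_j^3=0$, it
follows that $X^3=0$. Counting the omitted products according to $K$, we get
\[
  d=\codim X\le 2^\ell\, e^{-N/2100}\,|\Gamma| .
\]
As $|\Gamma|\le2^\ell|G|$, the right side of \eqref{eq:holder} is at most
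$3\cdot2^{4\ell/3}\,e^{-N/6300}\,|G|$.

The number $\kappa$ of conjugacy classes of $G$ is at most
$\prod_j2p(n_j)\le2^\ell\prod_j e^{3\sqrt{n_j}}$. Choose $n_0$ so large that Theorem~\ref{thm:ideal}
holds and $16\,e^{3\sqrt n}<e^{n/6300}$ for all $n\ge n_0$. Since $3\cdot2^{7/3}<16$, we obtain
\[
  \sum_i\bigl(|R_i||T_i||U_i|\bigr)^{2/3}<\frac{|G|}{\kappa}\le\max_\chi\chi(1)^2 .
\]
For $\tau\ge2$ it follows that
\[
  \sum_i\bigl(|R_i||T_i||U_i|\bigr)^{\tau/3}
  \le\Bigl(\sum_i\bigl(|R_i||T_i||U_i|\bigr)^{2/3}\Bigr)^{\tau/2}
  <\max_\chi\chi(1)^\tau\le\sum_\chi\chi(1)^\tau . \qedhere
\]
\end{proof}

\citet{bcgpu} proved that there is an $\varepsilon>0$ such that no triple with the triple product
property in a finite group of Lie type yields $\omega<2+\varepsilon$. By the classification of finite
simple groups and Theorem~\ref{thm:mm}, only finitely many nonabelian simple groups remain. A triple
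in one of them can approach $\omega=2$ only if equality holds throughout \eqref{eq:pack}. But
$R^{-1}T=G$ forces $|U|=1$, and likewise for $R$ and $T$, so this cannot happen. After decreasing
$\varepsilon$, the same barrier therefore holds for all nonabelian finite simple groups.
Theorem~\ref{thm:mm} does not apply to the wreath products of abelian groups with $S_n$ in which
\citet{cksu} obtained their nontrivial bounds on $\omega$.

\end{document}
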